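\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmarginratio=1:1]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cb}{\mathrm{cb}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Completely bounded Bochner--Riesz means]{Completely bounded Bochner--Riesz means \\ and H\"ormander's problem for matrix-valued functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove three results on spectral multipliers and oscillatory integrals acting on matrix-valued functions. First, we solve the completely bounded form of H\"ormander's oscillatory integral problem in every odd dimension. The optimal bound holds in the Stein--Tomas range, and this range cannot be enlarged even for positive definite phases. In particular, the theorem of Guth, Hickman and Iliopoulou fails for matrices. Second, we find for all $p$ the critical index for complete $L_p$-boundedness of Bochner--Riesz means, over the class of elliptic operators with curved cospheres on compact manifolds of odd dimension. In every even dimension $n\ge4$ we find Laplace--Beltrami operators whose Bochner--Riesz means are uniformly bounded but not uniformly completely bounded. Third, for $n\ge3$ we construct conditionally negative norms on $\R^n$, of any finite smoothness and with positively curved unit sphere, for which every spectral multiplier that is completely bounded on some $L_p$, $p\ne2$, is H\"older continuous. For these lengths the completely bounded Bochner--Riesz conjecture is false however close $p$ is to $2$.
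\end{abstract}

\maketitle

\section*{\bf Introduction}

A conditionally negative length $\psi$ on a group defines a Laplacian on its von Neumann algebra, and the functions of this Laplacian are the Fourier multipliers with symbols $m\circ\psi$. Their $L_p$ theory rests on Euclidean estimates for matrix-valued functions, with constants that do not depend on the size of the matrices. For an operator $T$ between classical $L_p$ spaces, the relevant quantity is the completely bounded norm \cite{P}
$$\|T\|_{\cb,p}=\sup_{N\ge1}\big\|T\otimes\mathrm{id}:L_p(S_p^N)\to L_p(S_p^N)\big\|,$$
where $S_p^N$ is the Schatten class of $N\times N$ matrices. The Calder\'on--Zygmund part of this theory is now well developed. Junge, Mei and Parcet \cite{JMP} proved Mikhlin theorems in group algebras. Cadilhac, Conde-Alonso and Parcet \cite{CCP} obtained the weak $L_1$ endpoint for spectral multipliers, and further endpoint theorems have followed \cite{HWWX,L2,Ti}. In these results, matrices behave like scalars.

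A Mikhlin condition gives all $1<p<\infty$ at once. The next question is how much regularity a spectral multiplier needs for a given $p$. Its model case is the Bochner--Riesz problem, which is governed by curvature. Throughout the paper we write
$$\vartheta=\Big|\frac12-\frac1p\Big|.$$
The Bochner--Riesz conjecture states that $(1-|\xi|)_+^\alpha$ is an $L_p(\R^n)$ multiplier for $\alpha>\max\{n\vartheta-\frac12,0\}$. For scalar functions it follows from the proof of the local smoothing conjecture recently released by OpenAI, see \cite{W}. For matrix-valued functions the planar case is due to Lai \cite{L1}, and there are related planar restriction and local smoothing theorems \cite{HLW,LL}. For $n\ge3$, the best completely bounded result we know of requires $\alpha>(n-1)\vartheta$ \cite{CXY}. The interest of higher dimensions goes beyond summability. Automatic regularity of completely bounded radial multipliers drives the rigidity theorem of Lafforgue and de la Salle \cite{LS}, and de la Salle \cite{dS} has linked the approximation properties of $\mathrm{SL}_n(\Z)$ to the Kakeya problem.

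We consider three questions.

\begin{itemize}
\item[\textbf{i)}] \textbf{Oscillatory integrals.} For which $p$ do the operators introduced by H\"ormander \cite{H} have optimal decay in the completely bounded norm? Does convexity help, as it does for scalars?

\vskip3pt

\item[\textbf{ii)}] \textbf{Eigenfunction expansions.} What is the critical index for complete boundedness of Bochner--Riesz means on compact manifolds?

\vskip3pt

\item[\textbf{iii)}] \textbf{Lengths.} Does the completely bounded Bochner--Riesz conjecture hold for norms on $\R^n$ with positively curved unit sphere? Can their spectral multipliers be discontinuous? The last question is asked in \cite{dS} for bounded multipliers and the Euclidean norm.
\end{itemize}

From dimension three on, matrices no longer behave like scalars. The exponents in our results are
$$p_n=\frac{2(n+1)}{n-1}\qquad\mbox{and}\qquad\alpha_n(p)=\max\Big\{\frac{n-1}{2}\,\vartheta,\ n\vartheta-\frac12\Big\}.$$
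The two terms in the maximum agree at the Stein--Tomas exponent $p_n$.

Let $\beta\in C_c^\infty(\R^n\times\R^{n-1})$, let $\phi$ be real and smooth near its support, and set
$$T_\lambda f(z)=\int_{\R^{n-1}}e^{i\lambda\phi(z,\omega)}\beta(z,\omega)f(\omega)\,d\omega\qquad(\lambda\ge1).$$
This is a \emph{H\"ormander operator} if each map $\omega\mapsto\nabla_z\phi(z,\omega)$ is an immersed hypersurface with nondegenerate second fundamental form. It is \emph{positive definite} if that form is definite. H\"ormander asked when $\|T_\lambda\|_{p\to p}\lesssim\lambda^{-n/p}$. Stein \cite{St} proved this for $p\ge p_n$. Bourgain \cite{B} showed with indefinite phases that the range is sharp for odd $n$, while for even $n$ the threshold is $2(n+2)/n$ \cite{BG}. The phases arising in the Bochner--Riesz problem are positive definite. For these, Guth, Hickman and Iliopoulou \cite{GHI} proved the bound $\lambda^{-n/p+\varepsilon}$ in the larger range
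\begin{equation}\tag{GHI}\label{GHI}
p\ge2\,\frac{3n+1}{3n-3}\quad(n\mbox{ odd}),\qquad\quad p\ge2\,\frac{3n+2}{3n-2}\quad(n\mbox{ even}).
\end{equation}
We show that Stein's theorem survives matrix amplification, and that the gain from convexity does not.

\begin{ltheorem}\label{thmA}
Let $n\ge3$ and $2\le p\le\infty$.
\begin{itemize}
\item[\emph{i)}] Every H\"ormander operator satisfies $\|T_\lambda\|_{\cb,p}\lesssim\lambda^{-\frac{n-1}2+\alpha_n(p)}$. In particular, $\|T_\lambda\|_{\cb,p}\lesssim\lambda^{-n/p}$ for $p\ge p_n$.
\item[\emph{ii)}] There is a positive definite H\"ormander operator with real analytic phase such that, for large $\lambda$,
$$\|T_\lambda\|_{\cb,p}\gtrsim\lambda^{-\frac{n-1}2+\lfloor\frac{n-1}2\rfloor\vartheta}+\lambda^{-\frac np}.$$
\end{itemize}
Thus, for odd $n$, the estimate in \emph{i)} is optimal for every $p$, even among positive definite operators.
\end{ltheorem}

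In $\R^3$, for instance, the threshold for positive definite phases is $10/3$ for scalars and $4$ for matrices.

Next, let $X$ be a compact $n$-dimensional manifold without boundary, equipped with a smooth density. We call $P$ \emph{admissible} if it is a nonnegative self-adjoint classical elliptic pseudodifferential operator of order one on $X$, with principal symbol $\sigma$, whose cospheres $\{\sigma(z,\cdot)=1\}$ have nonvanishing Gaussian curvature. This is the standard class for the problem \cite[Chapter 5]{So}, and it contains $\sqrt{-\Delta_g}$ for every Riemannian metric $g$. The inequality under study is
\begin{equation}\tag{BR}\label{BR}
\sup_{R>0}\big\|(1-P/R)_+^\alpha\big\|_{\cb,p}<\infty.
\end{equation}

\begin{ltheorem}\label{thmB}
Let $n\ge3$, $1<p<\infty$ and $\alpha\ge0$.
\begin{itemize}
\item[\emph{i)}] If $\alpha>\alpha_n(p)$, then \eqref{BR} holds for every admissible operator.
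\item[\emph{ii)}] If $n$ is odd, there is an admissible operator on $\T^n$ for which \eqref{BR} fails whenever $\alpha<\alpha_n(p)$.
\item[\emph{iii)}] If $n$ is even, there are smooth metrics $g$ on $\T^n$, arbitrarily close to a flat one in $C^\infty$, such that \eqref{BR} fails for $\sqrt{-\Delta_g}$ whenever $\alpha<\frac{n-2}2\vartheta$.
\end{itemize}
\end{ltheorem}

On any compact Riemannian manifold the scalar means are uniformly bounded when $\alpha>n\vartheta-\frac12$ and $p$ satisfies \eqref{GHI}, see \cite[p.~257]{GHI}. For the metrics in iii), they are therefore uniformly bounded but not uniformly completely bounded in the nonempty range
$$2\,\frac{3n+2}{3n-2}\le p<2\,\frac{n+2}{n},\qquad n\vartheta-\frac12<\alpha<\frac{n-2}2\,\vartheta.$$

These examples have variable coefficients. The last theorem returns to the translation invariant setting of \cite{CCP}.

\begin{ltheorem}\label{thmC}
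Let $n\ge3$ and $\ell\in\{4,5,\dots,\infty\}$. There is a conditionally negative norm $\psi$ on $\R^n$, of class $C^\ell$ away from the origin and with positively curved unit sphere, which has the following property. Let $m\in L_\infty(\R_+)$ and suppose that $m\circ\psi$ is a completely bounded Fourier multiplier on $L_p(\R^n)$ for some $1<p<\infty$, $p\ne2$. Then $m$ agrees almost everywhere with a continuous function on $(0,\infty)$. If $\ell<\infty$, this function satisfies
$$|m(r)-m(s)|\le C\,\|m\circ\psi\|_{\cb,p}\,\Big|\log\frac rs\Big|^{\frac{\vartheta}{2\ell+2}},$$
so that $(1-\psi)_+^\alpha$ is not completely bounded on $L_p$ for $0\le\alpha<\vartheta/(2\ell+2)$. If $n\ge4$, then $\psi$ can be taken arbitrarily close to the Euclidean norm in $C^\ell(\mathbb S^{n-1})$.
\end{ltheorem}

This is a regularity theorem of the kind proved in \cite{LS}, but it holds for all $p\ne2$ in a fixed dimension. Two problems are not settled here. In even dimensions our upper and lower bounds do not match. For the Euclidean norm itself we obtain the conjectured index only for $p\ge p_n$ and $p\le p_n'$. Theorem \ref{thmC} shows that a proof of the remaining cases in dimension $n\ge4$ cannot be stable under $C^\ell$-small perturbations of the sphere, for any finite $\ell$.

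The upper bounds need a new form of the Stein--Tomas argument. Applied directly to matrices, the $TT^*$ method gives estimates from $L_2(S_2)$ to $L_p(S_p)$, which say nothing about $\|\cdot\|_{\cb,p}$. We start instead from the Schatten class version of Stein's interpolation, due to Frank and Sabin \cite{FS}, and insert complex powers of the constant matrix $\int W^{n+1}$, where $W$ is the dual weight. This matrix commutes with the operator under study, and it restores the exponent $p$ in the matrix variable.

The lower bounds come from one observation. A convex hypersurface in $\R^n$, $n\ge3$, can contain a sum of two curves. A matrix of waves whose frequencies lie in such a sum has rank one at every point. We arrange that elsewhere the same matrix has many singular values of comparable size. This concentration of singular values takes the place of the concentration in space in the examples of Bourgain \cite{B} and Minicozzi and Sogge \cite{MS}. For the sphere, the sum is Lenz's configuration from the unit distance problem \cite{E}. Sum sets also underlie the known examples of bounded multipliers which are not completely bounded \cite{P}.

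Section \ref{sec1} contains the matrix-valued Stein--Tomas theorem and the proof of Theorem \ref{thmA}. Theorems \ref{thmB} and \ref{thmC} are proved in Sections \ref{sec2} and \ref{sec3}. Implicit constants never depend on the size of the matrices.

\section{\bf Oscillatory integrals}\label{sec1}

The norms $\|\cdot\|_{\cb,p}$ interpolate by the complex method, and $\|T\|_{\cb,p}=\|T^*\|_{\cb,p'}$. We write $T$ for $T\otimes\mathrm{id}$ when no confusion can arise.

\subsection{A weighted Schatten estimate}

Fix $2<q<\infty$ and define $p$ by $\frac1p=\frac12-\frac1q$. Let $X$ be a $\sigma$-finite measure space. A \emph{weight pair} consists of a simple function $W:X\to M_N^+$, supported on a set of finite measure, and an invertible matrix $D\ge\int_XW^q$. Both act on $L_2(X;\C^N)$ by multiplication. For a positive bounded operator $\Pi$ on $L_2(X)$, let $[\Pi]_q$ be the least constant such that
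$$\big\|WD^{-\frac1{2q}}\,\Pi\,D^{-\frac1{2q}}W\big\|_{S_q(L_2(X;\C^N))}\le[\Pi]_q\,(\tr D)^{\frac1q}$$
for all $N$ and all weight pairs. This quantity is increasing in $\Pi$, and it is subadditive under sums and integrals. It does not increase when $\Pi$ is extended by zero to a larger measure space.

\begin{lemma}\label{lem1}
Every bounded operator $T:L_2(Y)\to L_2(X)$ satisfies
$$\|Tf\|_{L_p(X;S_p^N)}\le[TT^*]_q^{1/2}\,\|f\|_{L_2(Y;S_p^N)}.$$
\end{lemma}

\begin{proof}
The exponents $p/2$ and $q/2$ are conjugate. Hence the left side is the supremum of $\|W\cdot Tf\|_{L_2(S_2)}$ over simple $W\ge0$ with $\tr\int W^q<1$. Given such a $W$, choose a weight pair $(W,D)$ with $\tr D=1$ and set $h=D^{1/2q}f$. Constant matrices commute with $T$, so
$$W\cdot Tf=\big(WD^{-\frac1{2q}}T\big)h.$$
Regard $h$ as an operator from $\C^N$ to $L_2(Y;\C^N)$, and let $\frac1r=\frac12-\frac1{2q}=\frac1p+\frac1{2q}$. H\"older's inequality for Schatten norms gives
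$$\|W\cdot Tf\|_{L_2(S_2)}\le\big\|WD^{-\frac1{2q}}T\big\|_{S_{2q}}\|h\|_{S_r}\le[TT^*]_q^{1/2}\,\|h\|_{S_r}.$$
Since $r\ge2$ and $\|D^{1/2q}\|_{S_{2q}}=1$,
$$\|h\|_{S_r}^2=\Big\|\int_Yh(y)^*h(y)\,dy\Big\|_{S_{r/2}}\le\int_Y\|h(y)\|_{S_r}^2\,dy\le\int_Y\|f(y)\|_{S_p}^2\,dy.\qedhere$$
\end{proof}

\begin{lemma}\label{lem2}
Let $(\Pi_\zeta)_{0\le\Re\zeta\le1}$ be a uniformly bounded, weakly continuous family of operators on $L_2(X)$, analytic in the open strip, with $\Pi_{2/q}=\Pi\ge0$. Suppose that, for all real $s$, the operator $\Pi_{is}$ has norm at most $A_0$ and $\Pi_{1+is}$ has a kernel bounded by $A_1$. Then
$$[\Pi]_q\le A_0^{1-2/q}A_1^{2/q}.$$
\end{lemma}

\begin{proof}
Fix a weight pair and define
$$G(\zeta)=W^{q\zeta/2}D^{-\zeta/4}\,\Pi_\zeta\,D^{-\zeta/4}W^{q\zeta/2},$$
where powers of $W(x)$ are taken to vanish on its kernel. If $\Re\zeta=0$, the matrix factors are contractions and $\|G(\zeta)\|\le A_0$. If $\Re\zeta=1$, the kernel of $G(\zeta)$ is
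$$\Pi_\zeta(x,y)\,W(x)^{q\zeta/2}D^{-\zeta/2}W(y)^{q\zeta/2}.$$
Using $\int W^q\le D$ once in each variable, we get
$$\|G(\zeta)\|_{S_2}^2\le A_1^2\iint\tr\big(W(x)^qD^{-\zeta/2}W(y)^qD^{-\bar\zeta/2}\big)\,dx\,dy\le A_1^2\tr\big(DD^{-\zeta/2}DD^{-\bar\zeta/2}\big)=A_1^2\tr D.$$
The three lines theorem for Schatten classes \cite[Theorem 2.9]{Si} now gives
$$\|G(2/q)\|_{S_q}\le A_0^{1-2/q}A_1^{2/q}(\tr D)^{1/q}.\qedhere$$
\end{proof}

\begin{theorem}\label{ST}
Every H\"ormander operator satisfies $[T_\lambda T_\lambda^*]_{n+1}\lesssim\lambda^{-2n/p_n}$. Consequently,
$$\|T_\lambda f\|_{L_{p_n}(\R^n;S_{p_n})}\lesssim\lambda^{-n/p_n}\|f\|_{L_2(\R^{n-1};S_{p_n})}.$$
\end{theorem}

\begin{proof}
Take $q=n+1$, so that $p=p_n$. For finite sums we have $(\sum T_i)(\sum T_i)^*\lesssim\sum T_iT_i^*$. We may therefore assume that $\beta$ has small support and that, after a rotation, $z=(x,t)\in\R^{n-1}\times\R$ with $\det\partial_x\partial_\omega\phi\ne0$. Let $U(t)f=T_\lambda f(\cdot,t)$ and let $K$ be the kernel of $T_\lambda T_\lambda^*$. We use the two scalar estimates on which Stein's theorem is based \cite[Sections 2.1 and 2.2]{So}:
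\begin{equation}\label{disp}
\|U(t)\|_{2\to2}\lesssim\lambda^{-\frac{n-1}2},\qquad|K(z,z')|\lesssim\big(1+\lambda|z-z'|\big)^{-\frac{n-1}2}.
\end{equation}
The family $U(t)$ vanishes outside a compact interval $I$. Choose $\eta\in C_c^\infty(\R)$ equal to $1$ on $I-I$, and consider the entire family of distributions
$$k_\zeta(t)=c\,e^{\zeta^2}\eta(t)\,\frac{|t|^{q\zeta/2-1}}{\Gamma(q\zeta/4)},$$
with $c$ chosen so that $k_{2/q}=\eta$. The Fourier transform of $|t|^{w-1}/\Gamma(\frac w2)$ is $2^w\sqrt\pi\,|\tau|^{-w}/\Gamma(\frac{1-w}2)$. Hence $\widehat k_\zeta$ is uniformly bounded for $\Re\zeta=0$. For $\Re\zeta=1$ we have $|k_\zeta(t)|\lesssim|\eta(t)||t|^{(n-1)/2}$. By the three lines theorem, $\widehat k_\zeta$ is uniformly bounded on the whole strip.

Let $\mathcal U$ be the operator on $L_2(\R;L_2(\R^{n-1}))$ which acts as $U(t)$ at time $t$, and put $\Pi_\zeta=\mathcal U\,(k_\zeta*\cdot)\,\mathcal U^*$. For $\Re\zeta>0$ its kernel is $k_\zeta(t-t')K(z,z')$, so $\Pi_{2/q}=T_\lambda T_\lambda^*$. By \eqref{disp}, Lemma \ref{lem2} applies with $A_0\lesssim\lambda^{-(n-1)}$ and $A_1\lesssim\lambda^{-(n-1)/2}$. This gives
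$$[T_\lambda T_\lambda^*]_q\lesssim\lambda^{-(n-1)(1-1/q)}=\lambda^{-2n/p_n}.$$
The second assertion follows from Lemma \ref{lem1}.
\end{proof}

The constants depend only on those in \eqref{disp} and on the supports. In particular, they are uniform over compact families of phases and bounded families of amplitudes.

\subsection{Proof of Theorem \ref{thmA}}

\noindent\textbf{A. The upper bound.} At $p=2$ the estimate is the first inequality in \eqref{disp}, and at $p=\infty$ it is trivial. At $p=p_n$ it follows from Theorem \ref{ST} and H\"older's inequality on the support of $\beta$. Since $\alpha_n$ is affine in $1/p$ between these three exponents, interpolation gives i).

\vskip5pt

\noindent\textbf{B. The lower bound.} Suppose first that $n=2k+1$. Write $z=(x,y,t)$ and $\omega=(u,v)$, with $x,y,u,v\in\R^k$, and take
$$\phi(z,\omega)=x\cdot u+y\cdot v+\frac t2|u|^2-\frac1{2t}|v|^2+u\cdot v.$$
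Let $\beta$ be supported in $t>0$ and equal to $1$ near $(z_0,0)$, where $z_0=(0,0,1)$. The operator is positive definite, because $\nabla_z\phi$ parametrizes the graph of $\frac12(|u|^2+t^{-2}|v|^2)$. The Hessian of $\phi$ in $\omega$ and its inverse are the block matrices
$$H_t=\begin{pmatrix}t&1\\1&-1/t\end{pmatrix},\qquad H_t^{-1}=\frac12\begin{pmatrix}1/t&1\\1&-t\end{pmatrix}.$$
What matters is that the off-diagonal block of $H_t^{-1}$ is nonzero and independent of $t$.

Fix a small $\varepsilon>0$. Let $L=\lfloor\varepsilon^2\lambda/4\pi\rfloor$ and $N=L^k$. Index rows by $a\in\frac\varepsilon L\{0,\dots,L-1\}^k$ and columns by $b\in\frac{4\pi}{\varepsilon\lambda}\{0,\dots,L-1\}^k$, so that $a,b\in[0,\varepsilon]^k$. Define
$$f_{ab}(u,v)=\exp\Big(i\lambda\Big(\frac{a\cdot b}2-a\cdot u-b\cdot v\Big)\Big).$$
Up to diagonal unitary factors, $f(\omega)$ is the character table of $(\Z/L\Z)^k$. Hence $\|f(\omega)\|_{S_p}=N^{1/2+1/p}$ for all $\omega$. We restrict $f$ to a fixed ball containing the $\omega$-support of $\beta$.

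The phase in $T_\lambda f_{ab}(z)$ has the unique critical point $-H_t^{-1}(x-a,y-b)$, with critical value
$$\Phi_{ab}(z)=-\frac{|x-a|^2}{4t}+\frac{t|y-b|^2}4-\frac{(x-a)\cdot(y-b)}2+\frac{a\cdot b}2.$$
The terms in $a\cdot b$ cancel. Thus $\Phi_{ab}(z)$ is a function of $(z,a)$ plus a function of $(z,b)$, and the matrix $E(z)=(e^{i\lambda\Phi_{ab}(z)})$ has rank one and trace norm $N$. If $\varepsilon$ is small and $|z-z_0|\le\varepsilon$, then $\beta=1$ near the critical point. Stationary phase gives
$$T_\lambda f_{ab}(z)=c\,\lambda^{-\frac{n-1}2}e^{i\lambda\Phi_{ab}(z)}\big(1+O(\lambda^{-1})\big)$$
uniformly in $a,b,z$, with $c\ne0$. Pairing with $E(z)$, we obtain
$$\|T_\lambda f(z)\|_{S_p}\ge\frac1N\big|\tr\big(E(z)^*T_\lambda f(z)\big)\big|\gtrsim\lambda^{-\frac{n-1}2}N.$$
Therefore $\|T_\lambda\|_{\cb,p}\gtrsim\lambda^{-(n-1)/2}N^\vartheta\approx\lambda^{-(n-1)/2+k\vartheta}$.

If $n=2k+2$, add $x_0w+\frac t2w^2$ to the phase, with new variables $x_0,w\in\R$, and keep the same $f$. The stationary phase formula gains a factor of size $\lambda^{-1/2}$ which does not depend on $a,b$, so the conclusion is unchanged. Finally, the bound $\|T_\lambda\|_{\cb,p}\gtrsim\lambda^{-n/p}$ holds already for scalars. Take $\beta\ge0$ and $f=e^{-i\lambda\phi(z_0,\cdot)}$; then $|T_\lambda f|\gtrsim1$ on a ball of radius comparable to $\lambda^{-1}$. \hfill$\square$

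\section{\bf Bochner--Riesz means on manifolds}\label{sec2}

By duality we assume $p\ge2$ throughout this section.

\subsection{Proof of Theorem \ref{thmB} i)}

We need two classical consequences of the Lax--H\"ormander parametrix for an admissible operator $P$. Let $d$ be a Riemannian distance on $X$ and let $\varepsilon>0$ be small.

\begin{itemize}
\item[\textbf{P1.}] There is a Schwartz function $\chi$ with $\chi(0)=1$ such that, for large $\lambda$, the operator $\chi(P-\lambda)$ is the sum of an operator with uniformly bounded kernel and finitely many operators given in local coordinates by
$$f\mapsto\lambda^{\frac{n-1}2}\int T_\lambda^{y_n}\big(f(\cdot,y_n)\big)\,dy_n.$$
Here $y_n$ ranges over a compact interval, and the $T_\lambda^{y_n}$ are H\"ormander operators whose phases depend smoothly on $y_n$ and whose amplitudes lie in a bounded subset of $C_c^\infty$. See \cite[Lemma 5.1.3 and the proof of Corollary 2.2.3]{So}.

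\vskip3pt

\item[\textbf{P2.}] If $|s|\le\varepsilon$ and $d(x,y)\ge C|s|$, then $|e^{isP}(x,y)|\lesssim|s|\,d(x,y)^{-n-1}$.
\end{itemize}

To see P2, recall from \cite[Section 4.1]{So} that, modulo a smooth function, the kernel of $e^{isP}$ is locally $\int e^{i(\varphi(x,y,\xi)+s\sigma(y,\xi))}b(s,x,y,\xi)\,d\xi$. Here $b$ is a symbol of order zero, and $\varphi=(x-y)\cdot\xi+O(|x-y|^2|\xi|)$ is homogeneous of degree one. In the region considered, the $\xi$-gradient of the phase is comparable to $d(x,y)$. Integration by parts on dyadic shells then bounds the $s$-derivative of the kernel by $Cd(x,y)^{-n-1}$. The kernel vanishes off the diagonal at $s=0$, and P2 follows.

\vskip5pt

\noindent\textbf{A. Spectral clusters.} Let $p=p_n$, $q=n+1$ and $\gamma=\alpha_n(p_n)=n\vartheta-\frac12$. If $S$ is one of the oscillatory operators in P1, then
$$SS^*=\lambda^{n-1}\int T_\lambda^{y_n}(T_\lambda^{y_n})^*\,dy_n.$$
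Using coordinates in which the density is Lebesgue measure, Theorem \ref{ST} gives $[SS^*]_q\lesssim\lambda^{n-1-2n/p}=\lambda^{2\gamma}$. If $S$ has a bounded kernel, then $[SS^*]_q\lesssim1$, by Lemma \ref{lem2} for a constant family. Hence $[\,|\chi|^2(P-\lambda)]_q\lesssim\lambda^{2\gamma}$. Since $|\chi|\ge\frac12$ near $0$, monotonicity and subadditivity give
$$[1_{[l,l+1]}(P)]_q\lesssim(1+l)^{2\gamma}\qquad(l=0,1,2,\dots).$$
For bounded $l$ we have used that the projection has a bounded kernel. By Lemma \ref{lem1}, every bounded function $F$ satisfies
\begin{equation}\label{cluster}
\big\|F(P):L_2(X;S_p)\to L_p(X;S_p)\big\|^2\lesssim\sum_{l\ge0}(1+l)^{2\gamma}\sup_{[l,l+1]}|F|^2.
\end{equation}

\vskip3pt

\noindent\textbf{B. Localization.} We now follow the scalar argument of Fefferman and Stein \cite{F}, in the form used on manifolds \cite[Section 5.2]{So}. For bounded $R$ the means have bounded kernels, so let $R$ be large. Extend $(1-\tau)_+^\alpha$ from $\tau\ge0$ to a compactly supported function $\mu$ on $\R$ which is smooth except at $\tau=1$. Then $e^{is}\widehat\mu(s)$ is a symbol of order $-1-\alpha$. A dyadic partition of unity in $s$ gives $\mu=\sum_{j\ge0}\mu_j$, with $\widehat\mu_j$ supported in $|s|\le2^{j+1}$ and
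\begin{equation}\label{muj}
\|\widehat\mu_j\|_1\lesssim2^{-j\alpha},\qquad|\mu_j(\tau)|\lesssim_M2^{-j\alpha}\big(1+2^j|\tau-1|\big)^{-M}\quad\mbox{for all }M.
\end{equation}
Let $J$ be the largest integer with $2^{J+1}\le\varepsilon R$. Fix $j\le J$, and put $r=2^j/R$ and $B_j=\mu_j(P/R)$. By \eqref{cluster} and \eqref{muj},
$$\big\|B_j:L_2(S_p)\to L_p(S_p)\big\|\lesssim2^{-j\alpha}R^\gamma(2^{-j}R)^{1/2}=2^{-j(\alpha-\gamma)}r^{-n\vartheta}.$$
Partition $X$ into sets $Q$ of diameter at most $r$ whose $2Cr$-neighbourhoods $Q^*$ have bounded overlap. H\"older's inequality gives $\|1_Qf\|_{L_2(S_p)}\lesssim r^{n\vartheta}\|1_Qf\|_{L_p(S_p)}$, and therefore
$$\Big\|\sum_Q1_{Q^*}B_j1_Q\Big\|_{\cb,p}\lesssim2^{-j(\alpha-\gamma)}.$$
By P2 and \eqref{muj}, the rest of $B_j$ has a kernel dominated by a multiple of $2^{-j\alpha}r\,d(x,y)^{-n-1}1_{d(x,y)\ge r}$. Schur's test bounds its completely bounded norm by a multiple of $2^{-j\alpha}$. We have proved, for $p=p_n$, that
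\begin{equation}\label{Bj}
\|B_j\|_{\cb,p}\lesssim2^{-j(\alpha-\alpha_n(p))}.
\end{equation}
The remainder $\sum_{j>J}\mu_j$ obeys the pointwise bound in \eqref{muj} with $j=J$. For it $r\approx1$, no localization is needed, and we get \eqref{Bj} with $j=J$.

At $p=2$, the estimate \eqref{Bj} is immediate. At $p=\infty$, P1 gives $\|1_{[l,l+1]}(P)\|_{2\to\infty}\lesssim(1+l)^{(n-1)/2}$. By orthogonality, \eqref{cluster} then holds for scalar functions with $\gamma=\frac{n-1}2=\alpha_n(\infty)$, and the argument above bounds the scalar $L_\infty$ norm of $B_j$. For integral operators on $L_\infty$ this is also the completely bounded norm. The same applies to the remainder. By interpolation \eqref{Bj} holds for all $2\le p\le\infty$, and we sum over $j$. \hfill$\square$

\subsection{Proof of Theorem \ref{thmB} ii) and iii)}

We first pass from the means to the resolvent.

\begin{lemma}\label{res}
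If \eqref{BR} holds, then $\|(P-\lambda-i)^{-1}\|_{\cb,p}\lesssim\lambda^\alpha$ for $\lambda\ge1$.
\end{lemma}

\begin{proof}
For $s\ge0$, the beta integral gives
$$\frac1{s-\lambda-i}=(\alpha+1)\int_0^\infty\Big(1-\frac sR\Big)_+^\alpha\frac{R^\alpha\,dR}{(R-\lambda-i)^{\alpha+2}}.$$
Moreover, $\int_0^\infty R^\alpha|R-\lambda-i|^{-\alpha-2}\,dR\lesssim\lambda^\alpha$.
\end{proof}

Let $X=(\R/20\Z)^n$, with points $z=(x,t)$ and dual variables $(\xi,\tau)\in\R^{n-1}\times\R$. Let $P$ be admissible, with principal symbol $\sigma(t,\xi,\tau)$ independent of $x$. A \emph{lens of order $k$} for $P$ is a pair of smooth maps $\xi(u,v)$ and $\tau(t,u,v)$, defined for $|t|\le4$ and $(u,v)$ near $0$ in $\R^k\times\R^k$, with the following properties.

\begin{itemize}
\item[\textbf{L1.}] At the points $(t,\xi(u,v),\tau(t,u,v))$ we have $\sigma=1$ and $|\nabla_\xi\sigma|<\partial_\tau\sigma$.
\item[\textbf{L2.}] For $|t|\le1$, the covector $(\xi(u,v),\tau(t,u,v))$ is a function of $u$ plus a function of $v$.
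\item[\textbf{L3.}] For $2\le|t|\le3$, the matrix $\int_0^t\partial_u\partial_v\tau(s,0,0)\,ds$ is invertible.
\end{itemize}

\begin{lemma}\label{lens}
If $P$ has a lens of order $k$, then $\|(P-\lambda-i)^{-1}\|_{\cb,p}\gtrsim\lambda^{k\vartheta}$ for large $\lambda$.
\end{lemma}

\begin{proof}
We work in the chart $|x|<5$, $|t|<4$. By L1, the phase
$$S_{uv}(x,t)=x\cdot\xi(u,v)+\int_0^t\tau(s,u,v)\,ds$$
satisfies $\sigma(t,\nabla S_{uv})=1$. For $b$ in a bounded set of test functions in the chart, the expansion of a pseudodifferential operator on an oscillating function \cite[Chapter VIII]{Ta} gives
\begin{equation}\label{WKB}
(P-\lambda-i)\big(e^{i\lambda S_{uv}}b\big)=-i\,e^{i\lambda S_{uv}}(V_{uv}+c_{uv})b+O(\lambda^{-1}),
\end{equation}
uniformly on $X$ and in $u,v$. Here $V_{uv}$ is the vector field $\nabla_{\xi,\tau}\sigma(t,\nabla S_{uv})\cdot\nabla_z$, and $c_{uv}$ is a smooth function independent of $\lambda$.

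Fix $b_0\in C_c^\infty(\{|x|<1\})$ with $b_0(0)=1$, and solve
$$(V_{uv}+c_{uv})b_{uv}=0,\qquad b_{uv}(x,0)=b_0(x).$$
By L1 the solution is smooth in $(z,u,v)$ and vanishes for $|x|\ge1+|t|$. Take $\eta\in C_c^\infty(-3,3)$ equal to $1$ on $[-2,2]$, and set
$$w_{uv}=e^{i\lambda S_{uv}}\eta(t)\,b_{uv},\qquad F_{uv}=-i\,e^{i\lambda S_{uv}}(V_{uv}\eta)\,b_{uv}.$$
The resolvent is a contraction on $L_2(X)$, so \eqref{WKB} yields
\begin{equation}\label{quasi}
\big\|w_{uv}-(P-\lambda-i)^{-1}F_{uv}\big\|_2\lesssim\lambda^{-1}.
\end{equation}
Let $u,v$ range over $\Lambda=\lambda^{-1}\Z^k\cap B(0,\rho)$, where $\rho$ is a small constant, and put $N=|\Lambda|\approx\lambda^k$.

\vskip5pt

\noindent\textbf{A. The source has small singular values.} We claim that the matrix $F(z)=(F_{uv}(z))$ has operator norm $O(N^{1/2})$. It vanishes unless $2\le|t|\le3$. For such $t$ and $u,u',v\in B(0,2\rho)$, put $\Psi(v)=S_{uv}(z)-S_{u'v}(z)$. If $\rho$ is small, L3 gives
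$$c|u-u'|\le|\nabla\Psi|\le1,\qquad|\partial^\nu\Psi|\lesssim_\nu|u-u'|.$$
Using smooth cutoffs in $u$ and $v$ supported in $B(0,2\rho)$, we view $F(z)$ as a corner of a matrix $\widetilde F$ indexed by $\lambda^{-1}\Z^k$. By Poisson summation,
$$(\widetilde F\widetilde F^*)_{uu'}=\lambda^k\sum_{l\in\Z^k}\int e^{i\lambda(\Psi(v)-2\pi l\cdot v)}A(z,u,u',v)\,dv,$$
where $A(z,u,u',\cdot)$ lies in a bounded set of test functions. Integration by parts in each term bounds this by $C\lambda^k(1+\lambda|u-u'|)^{-k-1}$. The claim follows from Schur's test. Hence
$$\|F\|_{L_p(S_p^N)}\lesssim N^{1/2+1/p}.$$

\vskip3pt

\noindent\textbf{B. The solution correlates with a matrix of rank one.} Let $B$ be a ball about $0$, contained in $|t|<1$, on which $\Re b_{uv}\ge\frac12$ for all $u,v\in B(0,\rho)$. Put $G_{uv}=1_Be^{i\lambda S_{uv}}$. By L2 the matrix $G(z)$ has rank one on $B$, so $\|G\|_{L_{p'}(S_{p'}^N)}\approx N$. By \eqref{quasi}, for large $\lambda$,
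$$\Re\sum_{u,v\in\Lambda}\big\langle(P-\lambda-i)^{-1}F_{uv},G_{uv}\big\rangle\ge N^2\Big(\frac{|B|}2-\frac C\lambda\Big)\gtrsim N^2.$$
Thus $N^2\lesssim\|(P-\lambda-i)^{-1}\|_{\cb,p}\,N^{3/2+1/p}$, which is the assertion.
\end{proof}

By Lemmas \ref{res} and \ref{lens}, \eqref{BR} forces $\alpha\ge k\vartheta$ whenever $P$ has a lens of order $k$. It remains to construct lenses. Fix a smooth even function $h\ge0$, not identically zero and supported in $1<|t|<2$, and let $\varepsilon>0$ be small.

\vskip5pt

\noindent\textbf{Odd dimensions.} Let $n=2k+1$ and write $\xi=(u,v)$. Take a smooth cutoff $\chi_0$ equal to $1$ near $0$, and a small $\rho_0>0$. Replace the north cap of the unit sphere by the graph of
$$\sqrt{1-|\xi|^2}+\chi_0(\xi/\rho_0)\Big(1-\frac{|\xi|^2}2-\sqrt{1-|\xi|^2}+\varepsilon h(t)\,u\cdot v\Big).$$
The perturbation is $O(\rho_0^2+\varepsilon)$ in $C^2$, so the resulting closed surface has positive curvature for every $t$. Let $\sigma(t,\cdot)$ be the gauge of the convex body it bounds. Let $P$ be a self-adjoint operator with principal symbol $\sigma$, made nonnegative by adding a constant. Then $P$ is admissible, and
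$$\xi(u,v)=(u,v),\qquad\tau(t,u,v)=1-\frac{|u|^2+|v|^2}2+\varepsilon h(t)\,u\cdot v$$
is a lens of order $k=\frac{n-1}2$. The other condition, $\alpha\ge n\vartheta-\frac12$, is already necessary for scalar functions \cite[Section 5.2]{So}. This proves ii).

\vskip5pt

\noindent\textbf{Even dimensions.} Let $n=2k+2$ and write $\xi=(\xi',\xi'',\xi_0)\in\R^k\times\R^k\times\R$. Let $g$ be the metric whose dual quadratic form is
$$\sigma^2=|\xi|^2+\tau^2-2\varepsilon h(t)\,\xi'\cdot\xi''.$$
Consider
$$\xi(u,v)=\Big(u,v,\sqrt{\tfrac14-|u|^2}\Big),\qquad\tau(t,u,v)=\sqrt{\tfrac34-|v|^2+2\varepsilon h(t)\,u\cdot v}.$$
Properties L1 and L2 are immediate. Property L3 holds because $\partial_u\partial_v\tau(t,0,0)$ is $2\varepsilon h(t)/\sqrt3$ times the identity. This is a lens of order $k=\frac{n-2}2$ for $\sqrt{-\Delta_g}$, and iii) follows. \hfill$\square$

\begin{remark}
Apply part i) on the flat torus to the functions $(e^{i(a-b)\cdot x}A_{ab})_{a,b\in\Z^n}$. After rescaling and passing to the limit, we see that $(1-|a-b|)_+^\alpha$, with $a,b\in\R^n$, is a completely bounded Schur multiplier on $S_p$ for $\alpha>\alpha_n(p)$. Now let $\psi=|\mathrm b|^2$ be a length on a discrete group, given by a cocycle $\mathrm b$ with values in $\R^n$. Then $\psi(gh^{-1})=|\mathrm b(g^{-1})-\mathrm b(h^{-1})|^2$. Hence the Herz--Schur multipliers $(1-\sqrt\psi/R)_+^\alpha$ are uniformly completely bounded on $S_p$ in the same range.
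\end{remark}

\section{\bf Spectral multipliers of conditionally negative norms}\label{sec3}

We use the easy half of Fourier--Schur transference \cite{NR}, together with a criterion for conditional negativity.

\begin{lemma}\label{trans}
Let $a_u,b_v\in\R^n$ for $1\le u,v\le N$, and let $M\in L_\infty(\R^n)$ be continuous at the points $a_u-b_v$. Then every $N\times N$ matrix $A$ satisfies
$$\big\|\big(M(a_u-b_v)A_{uv}\big)\big\|_{S_p}\le C_n\|M\|_{\cb,p}\|A\|_{S_p}.$$
\end{lemma}

\begin{proof}
Let $g_\varepsilon(x)=e^{-\varepsilon|x|^2}$ and $f_A(x)=g_\varepsilon(x)(e^{i(a_u-b_v)\cdot x}A_{uv})$. Then $\|f_A\|_{L_p(S_p)}=\|g_\varepsilon\|_p\|A\|_{S_p}$. Let $T_M$ be the Fourier multiplier with symbol $M$. Plancherel's theorem gives
$$\lim_{\varepsilon\to0}\frac{\langle T_Mf_A,f_B\rangle}{\|g_\varepsilon\|_2^2}=\sum_{u,v}M(a_u-b_v)A_{uv}\overline{B_{uv}}.$$
Since $\|g_\varepsilon\|_p\|g_\varepsilon\|_{p'}\le C_n\|g_\varepsilon\|_2^2$, the result follows by duality.
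\end{proof}

A \emph{bump of height $\delta$ and width $\rho$} is an even function $g$ on $\R^n$, homogeneous of degree one and smooth away from $0$, with two further properties. It is supported in a double cone of aperture $O(\rho)$, and on $\mathbb S^{n-1}$ it satisfies $|\partial^\nu g|\lesssim_\nu\delta\rho^{-|\nu|}$.

\begin{lemma}\label{cn}
Let $\psi=|\cdot|+\sum_ig_i$, where the $g_i$ are bumps of height $\delta_i$ and width $\rho_i\le1$, with uniform implicit constants. If $\sum\delta_i\rho_i^{-2}$ is small enough, then $\psi$ is a conditionally negative norm with positively curved unit sphere.
\end{lemma}

\begin{proof}
The perturbation is small in $C^2(\mathbb S^{n-1})$, so $\psi$ is a norm with positively curved unit sphere. Let $\sum_{j\in\Z}\eta(2^{-j}\xi)=1$ be a smooth radial dyadic partition of unity. For a single bump, integration by parts gives $|\widehat{g\eta}(x)|\lesssim\delta\rho^{n-1}(1+\rho|x|)^{-n-2}$. Hence, for $x\ne0$,
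$$|\widehat g(x)|\le\sum_{j\in\Z}2^{j(n+1)}|\widehat{g\eta}(2^jx)|\lesssim\delta\rho^{-2}|x|^{-n-1}.$$
Away from $0$, the Fourier transform of $|\xi|$ is $-c_n|x|^{-n-1}$ with $c_n>0$. So $\widehat\psi=-w$ away from $0$, where $w\ge0$ is even, continuous and homogeneous of degree $-n-1$. We conclude that
$$\psi(\xi)=(2\pi)^{-n}\int_{\R^n}\big(1-\cos(x\cdot\xi)\big)w(x)\,dx.$$
Indeed, the difference of the two sides has Fourier transform supported at $0$. It is therefore a polynomial, and it vanishes because it is even and homogeneous of degree one. This formula shows that $\psi$ is conditionally negative.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thmC}.} By duality we may assume $p>2$.

\vskip5pt

\noindent\textbf{A. The initial norm.} We choose a smooth norm $\psi_0$ and curves $a(u)$, $b(v)$ such that $(u,v)\mapsto a(u)-b(v)$ is an immersion into $\{\psi_0=1\}$ near $u=v=0$. For $n\ge4$, take $\psi_0=|\cdot|$ and
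$$a(u)=\tfrac1{\sqrt2}(\cos u,\sin u,0,0,\dots,0),\qquad b(v)=\tfrac1{\sqrt2}(0,0,\cos v,\sin v,0,\dots,0).$$
For $n=3$, take $a(u)=(u,0,1-u^2/2)$ and $b(v)=(0,-v,v^2/2)$. The function
$$\psi_1(\xi)=\tfrac12\Big(|\xi_3|+\sqrt{\xi_3^2+2\xi_1^2+2\xi_2^2}\Big)$$
equals $1$ at $a(u)-b(v)$, and $\psi_1-|\cdot|$ vanishes to order four at the poles. Cutting off this difference to a double cone of small aperture $\rho_0$ gives a bump $g_0$ of height $\rho_0^4$ and width $\rho_0$. We let $\psi_0=|\cdot|+g_0$.

\vskip5pt

\noindent\textbf{B. The perturbation.} Put $\delta_j=2^{-j}$, and let
$$\rho_j=2^{-j/(\ell+1)}\quad\mbox{if }\ell<\infty,\qquad\quad\rho_j=2^{-\sqrt j}\quad\mbox{if }\ell=\infty.$$
Let $N_j$ be the power of two in $[\rho_j^{-1/2},2\rho_j^{-1/2})$. Let $U_j$ consist of $N_j$ equally spaced points in $[\frac1{2j+1},\frac1{2j}]$, and let $H^j$ be a Hadamard matrix indexed by $U_j\times U_j$. We only use indices $j\ge j_0$, with $j_0$ large.

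Consider the points $\xi_{uv}=a(u)-b(v)$ with $(u,v)\in\bigcup_{j\ge j_0}U_j\times U_j$. A point of level $j$ is at angular distance $\gtrsim j^{-2}\rho_j^{1/2}$ from all the others, and this is much larger than $\rho_j$. We may therefore choose even cutoffs $\chi_{uv}$ with pairwise disjoint supports, homogeneous of degree zero and adapted to the double cone of aperture $\rho_j$ about $\xi_{uv}$, such that $\chi_{uv}(\xi_{uv})=1$. Define
$$\psi=\psi_0+\sum_{j\ge j_0}(e^{\delta_j}-1)\sum_{u,v\in U_j}\frac{1-H^j_{uv}}2\,\chi_{uv}\,\psi_0.$$
For each integer $s$, the $j$-th term is $O(\delta_j\rho_j^{-s})$ in $C^s(\mathbb S^{n-1})$. Hence $\psi$ is $C^\ell$ away from $0$, and $\psi\to\psi_0$ in $C^\ell(\mathbb S^{n-1})$ as $j_0\to\infty$. The $j$-th term is a sum of at most $N_j^2\le4/\rho_j$ bumps of height $\delta_j$ and width $\rho_j$. Since $\sum\delta_j\rho_j^{-3}<\infty$, Lemma \ref{cn} applies when $j_0$ is large and, for $n=3$, $\rho_0$ is small. By construction, for $u,v\in U_j$,
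$$\psi(\xi_{uv})=\begin{cases}1&\mbox{if }H^j_{uv}=1,\\ e^{\delta_j}&\mbox{if }H^j_{uv}=-1.\end{cases}$$

\vskip3pt

\noindent\textbf{C. Regularity of the symbol.} Suppose first that $m$ is continuous, and let $K=\|m\circ\psi\|_{\cb,p}$. For $r>0$ and $u,v\in U_j$ we have
$$m\big(\psi(r\xi_{uv})\big)\,H^j_{uv}=\frac{m(r)+m(re^{\delta_j})}2\,H^j_{uv}+\frac{m(r)-m(re^{\delta_j})}2.$$
The matrix $H^j$ has $S_p$ norm $N_j^{1/2+1/p}$, while the matrix with all entries $1$ has norm $N_j$. Also $\|m\|_\infty\le K$. Lemma \ref{trans}, with $A=H^j$ and the points $ra(u)$, $rb(v)$, therefore gives
$$|m(r)-m(re^{2^{-j}})|\lesssim KN_j^{-\vartheta}\le K\rho_j^{\vartheta/2}\qquad(r>0,\ j\ge j_0).$$
Expanding $|\log(r/s)|$ in base two and using continuity, we obtain
\begin{equation}\label{mod}
|m(r)-m(s)|\lesssim K\sum_{j\ge J}\rho_j^{\vartheta/2}\qquad\mbox{whenever }\Big|\log\frac rs\Big|\le2^{-J}\mbox{ and }J\ge j_0.
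\end{equation}
The series converges for both choices of $\rho_j$. For $\ell<\infty$ its tail is $O(2^{-J\vartheta/(2\ell+2)})$. Together with $\|m\|_\infty\le K$, this is the stated H\"older estimate.

For general $m$, let $m_\kappa(r)=\int m(re^y)\kappa(y)\,dy$, where $\kappa$ runs through a smooth approximate identity of probability densities. The completely bounded norm is invariant under dilations, so $\|m_\kappa\circ\psi\|_{\cb,p}\le K$. Thus the $m_\kappa$ satisfy \eqref{mod} uniformly. By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly to a function which satisfies \eqref{mod} and equals $m$ almost everywhere. Finally, $(1-r)_+^\alpha$ is not H\"older continuous of any order greater than $\alpha$, which gives the assertion on Bochner--Riesz multipliers. \hfill$\square$

\begin{remark}
Theorem \ref{thmC} has a consequence for ordinary boundedness in a group algebra. Let $\mathrm G=\Z^n\times S_\infty$, where $S_\infty$ is the group of finitely supported permutations of $\mathbb N$, and regard $\psi$ as a length on $\mathrm G$ through the first factor. The algebra of $S_\infty$ is a $\mathrm{II}_1$ factor, so it contains a unital copy of every $M_N$. A uniform bound for the means $(1-\psi/R)_+^\alpha$ on $L_p(\mathcal L(\mathrm G))$ would therefore bound the Schur multipliers $(1-\psi(a-b))_+^\alpha$ for $a,b\in R^{-1}\Z^n$. For $\alpha>0$, continuity extends the bound to $a,b\in\R^n$. This is all that part C of the proof uses. So, for $\ell<\infty$, these means are not uniformly bounded on $L_p(\mathcal L(\mathrm G))$ when $0<\alpha<\vartheta/(2\ell+2)$.
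\end{remark}

\begin{remark}
The construction does not extend to the Euclidean norm. A matrix $(|a_u-b_v|^2)$ has rank at most $n+2$, so its entries cannot follow the pattern of a large Hadamard matrix.
\end{remark}

\end{document}
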